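# The Complexity of Quantified Constraint Satisfaction: Search Problems, Intermediate Degrees, and Undecidability

Claude

*Autonomous unpublished manuscript*

**Abstract**

The quantified constraint satisfaction problem (QCSP) asks whether a sentence built from constraints, conjunction and both quantifiers is true. Each finite constraint language $\Gamma$ on a finite domain gives a problem $\mathsf{QCSP}(\Gamma)$, and a long-running research program seeks to classify these problems. Seven complexity classes are known to occur, and it has been suggested that there are no others.

We prove that every NP search problem with unique solutions is polynomial-time Turing equivalent to some $\mathsf{QCSP}(\Gamma)$. In particular, one such problem is equivalent to integer factoring. This follows from a theorem that represents an arbitrary NP search problem by a constraint language. The theorem also shows that, unless P = NP, some $\mathsf{QCSP}(\Gamma)$ is neither tractable, nor NP-hard, nor coNP-hard, and that tractability of $\mathsf{QCSP}(\Gamma)$ is undecidable, indeed $\Sigma^0_2$-complete. Our languages have a semilattice polymorphism, and the results hold with or without constants.

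## 1 Introduction

**Background.** For every finite constraint language $\Gamma$ on a finite domain, the constraint satisfaction problem $\mathsf{CSP}(\Gamma)$ is in P or is NP-complete, and a decidable algebraic condition tells the two cases apart [5, 19]. The search for a comparable theorem about the quantified problem $\mathsf{QCSP}(\Gamma)$ has gone on for over twenty years [4].

Chen [7] introduced *collapsibility*, a property under which the QCSP reduces to the CSP. He isolated *sink algebras* as the obstacle to this reduction, showed that every three-element sink has a particular semilattice operation, and left the complexity of sinks open. Collapsibility was later subsumed by the polynomially generated powers property [8, 18]. Chen's conjectures [9] then predicted that every language with constants has a QCSP that is in P, NP-complete or PSPACE-complete.

Zhuk and Martin [21] refuted this prediction. They classified the three-element languages with constants, and found languages complete for coNP, DP and $\Theta_2^P$. Zhuk [20] then proved that every $\mathsf{QCSP}(\Gamma)$ is PSPACE-complete or lies in $\Pi_2^P$, and gave a $\Pi_2^P$-complete example. He considered it highly possible that these seven classes are the only ones. He asked whether this is so, and whether every $\mathsf{QCSP}(\Gamma)$ is in P, NP-hard or coNP-hard [20, Questions 4 and 5(6)].

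**Contributions.** To an NP search problem $V$ we associate a decision problem $\mathsf{SEL}(V)$, which asks for a solution that passes a test given as a circuit. Our main result, Theorem 2.4, is that *the complement of every problem $\mathsf{SEL}(V)$ is polynomial-time many-one equivalent to a problem $\mathsf{QCSP}(\Gamma)$*, where $\Gamma$ can be computed from $V$. It has three consequences.

- Every NP search problem with at most polynomially many solutions per input is polynomial-time Turing equivalent to a QCSP. Thus there is a QCSP in NP $\cap$ coNP that is equivalent to factoring.
- Unless P = NP, there is a QCSP that is neither in P, nor NP-hard, nor coNP-hard. This answers both of Zhuk's questions.
- Unless P = NP, the set of languages with a tractable QCSP is $\Sigma^0_2$-complete. So no effective classification of the tractable languages exists, even among languages with constants and a semilattice polymorphism.

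The difficulty lies in the upper bound. It is easy to write a formula that is false exactly when a given input has a solution. We must also ensure that no other formula over the same relations poses a harder question. Our relations force a formula to spell out the runs of a program which checks what the formula encodes. This program needs memory addresses, and obtains exponentially many of them from a list of linearly independent sums of universal variables.

Constraints cannot enforce independence, because identifying universal variables preserves truth. We instead force the formula to contain a family of candidate lists, one of which must be independent. The family can have polynomial size, and its correctness is verified using the addresses supplied by shorter lists. The argument fails only when the formula involves logarithmically many dimensions, and then exhaustive search applies.

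**Other related work.** Non-dichotomy theorems are known for several fragments of SNP [11] and for CSPs on infinite domains [3]. Idziak, Kawałek and Krzaczkowski [14] found intermediate circuit problems over finite algebras, assuming the Exponential Time Hypothesis and a conjectured circuit lower bound. Two ideas of Zhuk and Martin [21] are starting points for us. One is to use graphs of operations that an extra element can switch off. The other is that a QCSP can be easy because hard relations have only long definitions. Our family of lists is a rank condenser in the sense of [13, 12], although we need one that can be verified in a very restricted way. We also use pairwise independent sampling [10], the evaluation of circuits by alternation [6], and Ladner's diagonalization [16].

**Organization.** Section 2 fixes terminology and states the main theorem. Section 3 introduces rule systems, from which our languages are defined. Section 4 constructs the checking program, and Section 5 turns it into a rule system. Section 6 analyzes arbitrary formulas over the resulting language and completes the proof. Section 7 derives the consequences.

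## 2 Preliminaries

For a statement $\mathcal P$, we write $[\mathcal P]$ for its truth value in $\{0,1\}$. Logarithms are to base 2. Reductions are polynomial-time many-one reductions unless stated otherwise.

### 2.1 Quantified Constraint Satisfaction

A *constraint language* $\Gamma$ is a finite set of relations on a finite set $A$. A *term* is a variable or an element of $A$, the latter being called a *constant*. A *constraint* applies a relation of $\Gamma$ to terms.

**Definition 2.1** *The problem $\mathsf{QCSP_c}(\Gamma)$ is to decide the truth of a prenex sentence whose quantifier-free part is a conjunction of constraints. The problem $\mathsf{QCSP}(\Gamma)$ is its restriction to sentences without constants.*

Adding all singleton relations to $\Gamma$ gives a problem whose complexity lies between these two, so our results cover that convention as well. As usual, a sentence is true if and only if the existential player wins the game in which variables are set in the order of the prefix.

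A *semilattice polymorphism* of $\Gamma$ is an associative, commutative and idempotent binary operation which, applied coordinatewise, preserves every relation of $\Gamma$. If $\Gamma$ has one, then its CSP with constants is in P [15].

### 2.2 Linear Algebra

For a subspace $S\subseteq\mathbb F_2^n$ and a vector $\eta\in\mathbb F_2^n$, let $S[\eta]$ be 0 if $\eta\in S^\perp$ and 1 otherwise. We use three elementary facts:

- $S\subseteq S'$ if and only if $S[\eta]\le S'[\eta]$ for all $\eta$;
- $(S+S')[\eta]=S[\eta]\vee S'[\eta]$;
- $\dim S\ge K$ if and only if there is a $K$-dimensional subspace $Y$ with $S[\eta]=1$ for all nonzero $\eta\in Y$.

### 2.3 Search Problems

**Definition 2.2** *A* search problem *is a non-empty polynomial-time decidable set $V$ of pairs of binary strings, together with a polynomial-time computable, polynomially bounded function $m$, such that $(x,v)\in V$ implies $|v|=m(x)$. We write $V(x)=\{v:(x,v)\in V\}$.*

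**Definition 2.3** *An instance of $\mathsf{SEL}(V)$ is a finite list of pairs $(x,C)$, where $C$ is a Boolean circuit with $m(x)$ inputs. The question is whether, for some pair in the list, there is $v\in V(x)$ with $C(v)=1$.*

**Theorem 2.4** *For every search problem $V$ there is a constraint language $\Gamma$ with a semilattice polymorphism such that both $\mathsf{QCSP}(\Gamma)$ and $\mathsf{QCSP_c}(\Gamma)$ are equivalent to the complement of $\mathsf{SEL}(V)$. The language can be computed from polynomially clocked machines for $V$ and $m$.*

We will use the standard simulation of machines by uniform circuits in the following form.

**Fact 2.5** *(see [2]) For every search problem $V$ there are circuits $\mathcal C_{l,m}$, for $l,m\ge0$, accepting exactly the pairs $(x,v)\in V$ with $|x|=l$ and $|v|=m$. They consist of binary AND and OR gates over inputs, negated inputs and constants. Gate names have $O(\log(l+m+2))$ bits. Within the same space bound one can compute the output gate, and the type and predecessors of any gate. The construction is effective in a clocked machine for $V$.*

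## 3 Rule Systems

This section gives a general method for defining constraint languages and describes when a formula over such a language is true. A constraint will compute the *label* of one variable from the labels of others. It will also propagate a monotone bit, called the *flag*.

**Definition 3.1** *A* rule system *consists of a finite set $H$ of labels, a subset $G\subseteq H$ with a distinguished element $0$, a subset $H_0\subseteq H\setminus G$, and finitely many rules. A* rule *of arity $j\ge0$ is a pair $(\varphi,\gamma)$, where $\varphi$ is a partial function from $H^j$ to $H\setminus G$, and $\gamma:H^j\times\{0,1\}^j\to\{0,1\}$ is monotone in its last $j$ arguments.*

*One rule is the* input rule. *It has arity 1, its $\gamma$ is zero, and its $\varphi$ is total, with $\varphi(h)=\varphi(0)$ for $h\notin G$. In every other rule, $\varphi$ is undefined whenever an argument lies in $G$.*

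The *language of the system* has domain $A=\{\bot\}\cup(H\times\{0,1\})$. The element $(h,b)$ has label $h$ and flag $b$. The language contains the unary relation $R_0=\{\bot\}\cup(H_0\times\{0\})$. For each rule it also contains the relation of all tuples $(z_1,\ldots,z_j,z)$ such that

- some $z_i$ is $\bot$, or
- $z_i=(h_i,b_i)$ for all $i$, the value $\varphi(\bar h)$ is defined, and $z=(\varphi(\bar h),b)$ for some $b\ge\gamma(\bar h,\bar b)$.

In a constraint using this relation, the first $j$ terms are the *premises* and the last is the *conclusion*.

**Proposition 3.2** *The language of a rule system has a semilattice polymorphism.*

**Proof.** Put $(h,b)\wedge(h,b')=(h,\min(b,b'))$, and let all other meets be $\bot$. This is a semilattice operation preserving $R_0$. Take two tuples in the relation of a rule. If no premise of their meet is $\bot$, then their premises have the same labels, and hence so do their conclusions. The inequality for the flags follows from monotonicity. □

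Fix a formula $\Phi$ over such a language, with universal variables $y_1,\ldots,y_n$. Let $N$ be one more than the total number of variables.

We define *active* terms and constraints inductively. Universal variables and constants other than $\bot$ are active. A rule constraint is active if all its premises are, and then its conclusion, if it is a variable, is active too. Order the active rule constraints so that every existential premise is the conclusion of an earlier constraint. The first one with a given existential variable as conclusion is its *defining constraint*.

For $\tau\in G^n$, we assign a label $h_z(\tau)$ to each active term $z$. The variable $y_i$ gets $\tau_i$, and a constant gets its own label. An existential variable gets the value of $\varphi$ on the labels of the premises of its defining constraint.

**Definition 3.3** *The formula $\Phi$ is* coherent *if the following hold.*

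1. *For every $\tau$ and every active rule constraint, $\varphi$ is defined on the labels of the premises, and the conclusion is an active term whose label is this value.*
2. *For every $\tau$, each active term in an $R_0$ constraint has its label in $H_0$.*
3. *For every active existential variable $z$, the function $h_z$ depends only on universal variables that precede $z$.*

Suppose that $\Phi$ is coherent. Give universal variables flag 0, and constants their own flags. Let $b_z(\tau)$ be the least assignment of flags to the active existential variables such that the flag of $z$ is at least the value of $\gamma$ in every active constraint with conclusion $z$. It is computed by starting from 0 and raising flags in fewer than $N$ stages.

A *violation* at $\tau$ is either a term with flag 1 in an $R_0$ constraint, or an active constraint with $\gamma=1$ whose conclusion is a constant with flag 0.

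**Lemma 3.4** *If $\Phi$ is true, then it is coherent and has no violation. Conversely, $\Phi$ is true if it is coherent, has no violation, and each $b_z$ depends only on universal variables that precede $z$.*

**Proof.** Fix a winning strategy and consider the play with $y_i=(\tau_i,0)$. Induction along the active constraints shows that each active variable receives the label $h_z(\tau)$ and that condition 1 holds. Condition 2 follows, and condition 3 holds because the labels come from a strategy. The flags in the play are at least the flags $b_z(\tau)$, so there is no violation.

For the converse, let $\tau_i$ be the label played for $y_i$ if this lies in $G$, and 0 otherwise, including when $y_i=\bot$. The existential player sets inactive variables to $\bot$ and each active $z$ to $(h_z(\tau),b_z(\tau))$. This is a legal strategy by hypothesis. Every inactive rule constraint has a premise equal to $\bot$. By coherence, a universal variable occurs in no $R_0$ constraint, and occurs in an active constraint only as the premise of the input rule. That constraint holds by our choice of $\tau_i$. The remaining constraints hold by coherence and the absence of violations. □

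## 4 Programs

We now define a game between a *prover* and a *verifier*, governed by a finite program. The tape of the program has one cell for each vector in a list $F$. The program can lengthen its tape by assembling a new list $L$. In Section 5, a formula will be able to simulate the program faithfully as long as $F$ is linearly independent.

### 4.1 Positions and Moves

Fix a subspace $X\subseteq\mathbb F_2^n$. An *affine form* over $X$ is a function $f(\xi)=e\cdot\xi+b$, where $b\in\mathbb F_2$ and the *linear part* $e$ lies in $X$. An *entry* is a pair $(S,f)$ of a subspace $S\subseteq X$ and an affine form. Its *trace* at $(\eta,\xi)$ is the triple
$$(S[\eta],\ e\cdot\eta,\ f(\xi)).$$
An entry is determined by its traces.

A partial function on words is *regular* if it preserves length and its graph is recognized by a finite automaton reading pairs of letters.

**Definition 4.1** *A* program *has an alphabet $\Sigma=\mathbb F_2^\kappa$, a map $\iota:\Sigma\to\Sigma$ (applied to words letter by letter), a number $r$ of registers, a finite set of states including $q_0$ and $q_1$, and finitely many commands. A* position *is a tuple $(q,F,L,p,R,T)$. Here $q$ is a state, and $F$ and $L$ are lists of vectors of $X$. The length $k$ of $F$ is the* level, *and $p\in\Sigma^k$ is the* tape. *The* registers *$R$ are $r$ entries, and the* array *$T$ assigns an entry to each word of $\Sigma^k$. A position is* initial *if $q=q_0$ and both lists are empty.*

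Each command has a source state and zero, one or two target states. In a move, the prover executes a command whose source is the current state, and play continues in a target state. There are eight kinds of command. Components that are not mentioned stay unchanged.

- **tape**$(\rho)$, for a regular partial function $\rho$. It requires that $\rho(p)$ be defined, and replaces $p$ by $\rho(p)$.
- **update**$(\theta)$, for a Boolean condition $\theta$. The prover replaces $R$ by any $R^+$ such that, for all $\eta,\xi$, the condition holds of $X[\eta]$ and the traces of $R$, $R^+$ and $T[\iota(p)]$.
- **fill**. The prover replaces $T$ by any array.
- **append**. The linear part of the form in register 1 is appended to $L$.
- **renew**, with target $q_1$. The list $L$ replaces $F$ and is then emptied. The tape becomes $0\cdots0$, and the prover chooses $R$ and $T$.
- **and** and **or**, each with two targets.
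- **stop**, with no target. Its *payoff* at $w\in\mathbb F_2^n$ is $f(w)$, where $f$ is the form in register 1.

We need two notions of success for the prover.

**Definition 4.2** *A* plan *is a finite rooted acyclic graph in which each node carries a position and a legal move. The children of a node carry the resulting positions, one for each target. The root carries an initial position. The* value *of the plan at $w$ is computed from the payoffs, by taking conjunctions at* **and** *nodes, disjunctions at* **or** *nodes, and the value of the child elsewhere.*

**Definition 4.3** *In the* game at $w$, *the verifier picks the target of each* **and** *and the prover picks the target of each* **or**. *The prover wins on executing* **stop** *with payoff 1, or* **renew** *with $L$ linearly dependent. The prover loses on executing* **stop** *with payoff 0, or when no move is legal.*

Our program will have four further distinguished states, *scan*, *in*, *sol* and *end*. A position in state *scan* is *forced* if play from it reaches *end*, and each position on the way has exactly one legal move, of kind **tape** or **update**. Its *record* consists of two sequences: the forms in register 1 at the visits to *in*, and those at the visits to *sol*.

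**Theorem 4.4** *From a search problem $V$ one can construct a program with the following properties.*

1. *Given $x$, put $n=m(x)$ and $X=\mathbb F_2^n$. One can compute in polynomial time a plan whose value at every $w$ is $[w\in V(x)]$, and whose lists have length $O(\log(|x|+n+2))$.*
2. *Let $X$ be arbitrary and let $2^{\dim X}>N\geq 1$. Suppose that the prover has a strategy that wins the game at $w$ from an initial position within $N$ moves. Then some play of this strategy passes through a forced position whose record has the following form. The first sequence consists of constants spelling a string $x$. The second is $f_1,\ldots,f_m$, where the linear parts span $X$ and $(f_1(w),\ldots,f_m(w))\in V(x)$.*

### 4.2 The Program

At a level $k\ge1$, **tape** commands can simulate any deterministic Turing machine with $O(k)$ bits of memory, provided that $\Sigma$ is large enough. The head and the ends of the tape are marked in the letters. We let $\iota$ project onto a track with 32 bits per cell, so that $2^{32k}$ array entries can be addressed. The verifier can choose a string of $O(k)$ bits through **and** commands, and the prover can do so by choosing among commands.

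By Section 2.2, **update** commands can perform each of the following operations:

- load the addressed array entry, or copy a register;
- set a subspace to $0$, to $X$, to a sum of two subspaces, or to the span of a linear part;
- set a form to $0$, to $1$, or to a sum of two forms;
- *assert* an inclusion between subspaces, the move being illegal if it fails;
- let the prover choose an entry.

All but the last have at most one outcome. With a constant number of registers, the program can therefore sum array entries over any index set that its machine can enumerate. We write $S_z$ and $e_z$ for the subspace and the linear part stored at address $z$, and $W$ for a subspace kept in a register.

**Level 0.** From state $q_0$, set $W:=X$. The prover then repeatedly chooses one of two options, which use neither tape nor array.

- Choose $W_1,W_2$ and assert $W\subseteq W_1+W_2$. The verifier sets $W:=W_1$ or $W:=W_2$.
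- Choose a vector $e$, assert $W\subseteq\langle e\rangle$, append $e$, and renew.

**Level $k\ge1$.** From state $q_1$, spend at least $2^k$ moves counting. Then the prover chooses either *Advance* or *Verify*.

**Advance.** Put $K=k+1$. Let $\mathbb F$ be the field with $2^{16K}$ elements, represented using the first irreducible polynomial of degree $16K$. Let $I$ consist of its first $2^{7K}$ elements. Since $3^{10}<2^{16}$, conversion from ternary to binary identifies
$$Z=\{0,1,*\}^{10K}$$
with a subset of $\mathbb F$. A *line* of $Z$ is a set of three points that differ in just one coordinate. All of this can be handled in space $O(k)$, and $16K\le32k$, so elements of $\mathbb F$ can serve as addresses.

Set $W:=X$. The prover repeatedly chooses one of two options.

- *Shrink.* Fill the array. Assert $W\subseteq\sum_{z\in Z}S_z$. For every line $\{z,z',z''\}$, in every order, assert $S_z\subseteq S_{z'}+S_{z''}$. The verifier chooses $\alpha,\beta\in\mathbb F$. Set $W$ to the sum of the $S_z$ with $z\in Z\cap(\alpha I+\beta)$.
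- *Finish.* Fill the array. Assert $W\subseteq\sum_{0\le i<2^{10K}}\langle e_i\rangle$. The verifier chooses $\alpha\in\mathbb F$ and a $K$-element set $J\subseteq\{1,\ldots,16K\}$. For each $j\in J$, append
$$d_j=\sum_{0\le i<2^{10K}}(\alpha^i)_j\,e_i,$$
where $(\alpha^i)_j\in\mathbb F_2$ is the $j$th coordinate of $\alpha^i$. Then renew.

In each option, the verifier's choice takes at most $32K$ bits.

**Verify.** The prover chooses $l,m<2^k$ and fills the array. Enter state *scan*. For $i=1,\ldots,l+m$, load the entry at address $i$ into register 1. If $i\le l$, assert that its linear part is zero and visit *in*. Otherwise visit *sol*. Then assert that $e_{l+1},\ldots,e_{l+m}$ span $X$, and enter state *end*.

Next, walk down the circuit $\mathcal C_{l,m}$ from its output. At an AND or OR gate, use the command of the same name to select a predecessor. At the $i$th input, load the form at address $i$, add 1 if the input is negated, and stop. At a constant, stop with that payoff. Scratch space and registers are cleared on the way, so that the position on arrival at a gate does not depend on the path taken.

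### 4.3 Analysis of the Program

We first show that the verifier can force Advance to produce an independent list.

**Lemma 4.5** *A non-empty subset of $\{0,1,*\}^j$ that meets no line in exactly one point has at least $2^j$ elements.*

**Proof.** We use induction on $j$, the case $j=0$ being clear. Slice the set according to the last coordinate. Each slice meets no line in exactly one point. A line in the last direction through a point of the set shows that at least two slices are non-empty. □

**Lemma 4.6** *Suppose that $\dim W\ge K$ and that the assertions of the chosen option hold. In Shrink, the verifier can ensure that the new $W$ has dimension at least $K$. In Finish, the verifier can ensure that the appended vectors are independent.*

**Proof.** Choose a $K$-dimensional subspace $Y$ with $W[\eta]=1$ for all nonzero $\eta\in Y$.

Consider Shrink. For nonzero $\eta\in Y$, let $Z_\eta=\{z\in Z:S_z[\eta]=1\}$. The assertions imply that $Z_\eta$ is non-empty and meets no line in exactly one point. Hence $|Z_\eta|\ge2^{10K}$.

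For uniformly random $\alpha$ and $\beta$, the points $\alpha i+\beta$ with $i\in I$ are uniform and pairwise independent. The number of indices $i$ for which the point lies in $Z_\eta$ has mean at least $2^{7K}\cdot2^{-6K}=2^K$, and variance at most its mean. By Chebyshev's inequality, it is zero with probability at most $2^{-K}$. There are $2^K-1$ vectors $\eta$, so some pair $(\alpha,\beta)$ works for all of them. For this pair, the new $W$ satisfies $W[\eta]=1$ for all nonzero $\eta\in Y$.

Consider Finish. For nonzero $\eta\in Y$, the expression $\sum_i(e_i\cdot\eta)\alpha^i$ is a nonzero polynomial in $\alpha$ of degree less than $2^{10K}$. These polynomials have fewer than $2^{11K}$ roots altogether, so some $\alpha\in\mathbb F$ is a root of none. The $j$th coordinate of the value at $\alpha$ is $d_j\cdot\eta$. Thus no nonzero $\eta\in Y$ is orthogonal to all of $d_1,\ldots,d_{16K}$. These vectors therefore span a space of dimension at least $K$, and the verifier selects $K$ independent ones. □

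**Proof.** (Theorem 4.4) We begin with part 2. Under the given strategy, no assertion fails. At level 0 the verifier keeps $W\ne0$, so the vector appended is nonzero. At a level $k\ge1$, the initial count gives $2^k\le N<2^{\dim X}$, and hence $\dim X\ge k+1$. If the prover chooses Advance, the verifier follows Lemma 4.6.

Against this verifier, the prover never wins by a **renew**. As the play is finite, it enters Verify. The position in state *scan* is forced, and the assertions give its record the required form. Finally, the prover wins from the output gate against every verifier. By induction on gates, $\mathcal C_{l,m}$ accepts the values of the recorded forms at $w$.

We turn to part 1. Let $k^*\ge1$ be least with $2^{k^*}>\max(|x|,n)$. At level 0, the prover repeatedly halves the list of unit vectors, which takes $O(n+1)$ nodes. At levels $1\le k<k^*$ the prover chooses Advance. At every **renew**, the registers and array are reset to zero.

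During Advance, the prover maintains a list of generators of $W$, beginning with the unit vectors. If there are at most $2^{10K}$ generators, the prover stores them, padded with zeros, and chooses Finish. Otherwise, suppose there are $M>2^{10K}$ of them. Pad the list with zeros and index it as $u_{y,j}$, where $y\in\{0,1\}^{10K}$ and $1\le j\le\lceil M/2^{10K}\rceil$. For $z\in Z$, let $u_{z,j}$ be the sum of the $u_{y,j}$ over all $y$ that agree with $z$ outside its stars. The prover chooses Shrink with $S_z=\operatorname{span}_j u_{z,j}$.

For each $j$, the three vectors $u_{z,j}$ along a line sum to zero, so the assertions hold. The new $W$ has a list of at most
$$2^{7K}\cdot 2M/2^{10K}\le M/2^K$$
generators. Consequently there are at most $\log(n+1)/K$ rounds of Shrink, and the verifier chooses at most $32\log(n+1)+32K$ bits during the level.

The list $L$ produced at this level depends on $k$ and on these bits, *but not on the vectors in $F$*. So only polynomially many positions occur at the start of the next level, however many occurred at the start of this one. We use one node for each. From each starting position there are polynomially many plays through the level, each of polynomial length, since $2^K$ is polynomially bounded.

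At level $k^*$, the prover chooses Verify with $l=|x|$ and $m=n$. The array holds the bits of $x$ as constants, followed by the $n$ coordinate functions. For each list $F$, we use a single node for arrival at each gate. The resulting plan has polynomial size and can be computed in polynomial time. Every Verify part has value $[w\in V(x)]$, and hence so does the root. □

Note that the plan continues even when $F$ is dependent. This is harmless, because the legality of a move never involves the vectors in $F$.

## 5 From Programs to Constraint Languages

In this section we translate the program of Theorem 4.4 into a rule system, and plans into formulas. A position will be represented by a single variable. Its label, viewed as a function of the universal variables, will describe the whole position.

### 5.1 The Rules

Let
$$G=\mathbb F_2\times\Sigma\times\Sigma\times\mathbb F_2\times\mathbb F_2,$$
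and write its elements as $f=(f_g,f_a,f_{a'},f_c,f_w)$. An assignment $\tau\in G^n$ correspondingly splits into $g,c,w\in\mathbb F_2^n$ and $a,a'\in\Sigma^n$. The vectors $a$ and $a'$ will select two tape words. The vectors $c$ and $w$ will select the point at which traces are taken. The vector $g$ will be used to limit the number of addresses.

Fix a deterministic automaton over $\Sigma\times\Sigma$, with state set $\Lambda$, initial state $\lambda_0$ and transition function $\delta$. We choose it so that the state reached on a pair of words $(u,u')$ determines the statements
$$u=0\cdots0,\qquad u=\iota(u'),\qquad \rho(u)\text{ is defined},\qquad \rho(u)=u'$$
for every $\rho$ in the program, and also these statements with $u$ and $u'$ exchanged. We say that the statements are *read from* the state.

Let $E=\{0,1\}\times\mathbb F_2\times\mathbb F_2$, with the operation $\oplus$ that acts as $\vee,+,+$ in the three coordinates. Let $\Delta$ be the set of tuples
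$$(\chi,\lambda,\mu,P,P',t_0,t_1,\ldots,t_r),$$
with $\chi,P,P'\in\{0,1\}$, $\lambda,\mu\in\Lambda$ and $t_i\in E$. Here $\chi$ will describe $X$, the states $\lambda,\mu$ will describe $F,L$, and $P,P'$ will describe the tape. The triple $t_0$ will describe the array, and $t_1,\ldots,t_r$ the registers.

The label set $H$ is the disjoint union of $G$ and the following *sorts*.

| Sort | Labels |
|---|---|
| form | a copy of $G$ |
| span | $(s_g,s_c)\in\{0,1\}^2$ |
| coset | $(\beta,\nu)\in\mathbb F_2\times\{0,1\}$ |
| list | $\Lambda\cup\{\text{off}\}$ |
| pointer | $\{0,1\}^2\cup\{\text{off}\}$ |
| array | $E\cup\{\text{off}\}$ |
| data | $\Delta\cup\{\text{off}\}$ |
| one sort for each state $q$ | $\Delta\cup\{\text{off}\}$ |

The set $H_0$ consists of the labels of sort $q_0$ that are off or have $\lambda=\mu=\lambda_0$ and $P=P'=1$.

Apart from the input rule, each rule below is undefined on arguments of the wrong sorts, and whenever a stated requirement fails. The following *building rules* all have $\gamma=0$.

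1. *Forms.* The input rule sends each element of $G$ to its copy. There is a nullary rule for each form, and a rule that adds two forms.
2. *Spans.* A nullary rule gives $(0,0)$. A span $s$ and a form $f$ give $(s_g\vee f_g,\ s_c\vee f_c)$.
3. *Cosets.* A form $f$ gives $(f_g,0)$. Two cosets $(\beta,\nu)$ and $(\beta',\nu')$ give $(\beta,\ \nu\vee(\beta+\beta'))$, with the requirement $\nu=\nu'$.
4. *Initialization.* Three rules turn a coset $(\beta,\nu)$ into a list, a pointer and an array. The result is off if $\nu=1$. Otherwise it is $\lambda_0$, $(1,1)$ and $(0,0,0)$, respectively.
5. *Lists.* A list $\lambda$ and a form $f$ give off if $\lambda$ is off. Otherwise they give $\delta(\lambda,(f_a,f_{a'}))$, with the requirement $f_g=0$.
6. *Pointers.* There is a rule for each $\sigma\in\Sigma$, taking a pointer and a form $f$. It gives off if the pointer is off. Otherwise it sends $(P,P')$ to $(P\wedge[f_a=\sigma],\ P'\wedge[f_{a'}=\sigma])$, with the requirement $f_g=0$.
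7. *Arrays.* This rule takes an array $t$, a pointer, a span $s$ and a form $f$. It requires that the array be off exactly when the pointer is, and in that case gives off. For a pointer $(P,P')$, it gives $t$ if $P=0$, and $t\oplus(s_c,f_c,f_w)$ if $P=1$.
8. *Data.* This rule takes a span $s$, two lists, a pointer, an array, spans $s^1,\ldots,s^r$ and forms $f^1,\ldots,f^r$. It gives off if $s_g=1$. Otherwise it requires that no argument be off. It then gives the tuple with $\chi=s_c$, with $\lambda,\mu,(P,P'),t_0$ taken from the lists, pointer and array, and with $t_i=(s^i_c,f^i_c,f^i_w)$ for $i\ge1$. If $\chi=0$, it further requires that the first two coordinates of each of $t_0,\ldots,t_r$ vanish.

There is also a *command rule* for each command. It takes a data argument $d$ and, for each target, a *state argument* of the corresponding sort. The rule for **append** takes a form $f$ as well. The value is the copy of $d$ in the sort of the source state.

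Each state argument is required to be off exactly when $d$ is. If $d$ is not off, each state argument must agree with $d$, except as shown below. A superscript $+$ denotes a component of the state argument.

| Command | May differ | Requirements |
|---|---|---|
| **tape**$(\rho)$ | $P,P'$ | If $P=1$, then $\rho(u)$ is defined and $P'^+=[\rho(u)=u']$. If $P'=1$, then $P^+=[\rho(u')=u]$. Statements are read from $\lambda$. |
| **update**$(\theta)$ | $t_1,\ldots,t_r$ | If $P'=1$ and $u=\iota(u')$ is read from $\lambda$, then $\theta$ holds of $\chi$, $(t_i)_{i\ge1}$, $(t_i^+)_{i\ge1}$ and $t_0$. |
| **fill** | $t_0$ | None. |
| **append** | $\mu$ | $f_c$ is the second coordinate of $t_1$, and $\mu^+=\delta(\mu,(f_a,f_{a'}))$. |
| **renew** | all but $\chi$ | $\lambda^+=\mu$ and $\mu^+=\lambda_0$. Also $P^+=[u=0\cdots0]$ and $P'^+=[u'=0\cdots0]$, read from $\mu$. |
| **and**, **or**, **stop** | nothing | None. |

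In a command rule, $\gamma$ is 0 if the sorts are wrong, if $d$ is off, or if $\chi=1$. Otherwise $\gamma$ is

- the third coordinate of $t_1$, for **stop**;
- the conjunction or disjunction of the flags of the state arguments, for **and** or **or**;
- the flag of the state argument, for the other commands.

Let $\Gamma_V$ be the language of this rule system. It can be computed from the program.

### 5.2 Encoding Plans

**Proposition 5.1** *Given $x$, one can compute in polynomial time an instance of $\mathsf{QCSP}(\Gamma_V)$ that is false if and only if $V(x)\ne\emptyset$.*

**Proof.** Take the plan from Theorem 4.4(1), with $n=m(x)$ and $X=\mathbb F_2^n$. The formula begins with $\forall y_1\cdots\forall y_n$. All other variables are existential, and each is the conclusion of exactly one constraint.

An affine form $e\cdot\xi+b$ is encoded, using rule 1, by a variable with label $\sum_ie_i\tau_i+(0,0,0,0,b)$. A vector is encoded as a form with $b=0$. A subspace $S$ is encoded, by applying rule 2 to a basis, by a variable with label $(S[g],S[c])$.

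Consider a list $F=(e^1,\ldots,e^k)$. We can build a coset variable with label
$$\Big(e\cdot g,\ \bigvee_{i\le j}e^i\cdot g\Big)$$
from those for $(e,j-1)$ and $(e+e^j,j-1)$, using rule 3. For $e=0$ and $j=k$, this uses $O(2^k)$ coset variables.

Write $F\cdot a$ for the word $(e^1\cdot a,\ldots,e^k\cdot a)\in\Sigma^k$. Starting from this coset variable, rules 4 to 7 give the following variables. Each is off exactly when some $e^i\cdot g$ is 1.

- A list variable, whose label is the state reached on $(F\cdot a,F\cdot a')$.
- For each $p\in\Sigma^k$, a pointer variable with label $([F\cdot a=p],[F\cdot a'=p])$.
- For a given array $T$, an array variable whose label is the trace of $T[F\cdot a]$ at $(c,w)$. It is built by adding each entry $T[p]$ under the pointer for $p$.

We treat $L$ in the same way, and apply rule 8 to obtain a data variable for each node of the plan. Its label is off unless $g=0$. When $g=0$, its components are $X[c]$, the automaton states for $F$ and $L$, the pointer for the tape, and the traces of $T[F\cdot a]$ and of the registers.

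Give each node a state variable, obtained by the rule for its command from its data variable and the state variables of its children. For **append**, supply the form in register 1. The requirements in the table follow directly from the legality of the move. For instance, if $P'=1$ and $F\cdot a=\iota(F\cdot a')$, then $t_0$ is the trace of $T[\iota(p)]$, so $\theta$ holds. None of this uses independence of $F$. Finally, apply $R_0$ to the state variable of the root.

The formula is coherent. It has polynomial size because all lists have logarithmic length. The flag of the root is 1 exactly when $g=c=0$ and the plan has value 1 at $w$. Lemma 3.4 gives the result. □

## 6 Arbitrary Formulas

We now prove the upper bound.

**Proposition 6.1** *The problem $\mathsf{QCSP_c}(\Gamma_V)$ reduces to the complement of $\mathsf{SEL}(V)$.*

Fix an instance $\Phi$, with $n$ and $N$ as in Section 3. We first show that coherence can be tested in polynomial time. We then show that a violation in a coherent formula yields a winning strategy for the prover.

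### 6.1 Testing Coherence

An *affine label* is a function $\tau\mapsto\sum_ie_i\tau_i+f_0$, where $f_0\in G$ and the *linear part* $e$ lies in $\mathbb F_2^n$. A *guard* is a set $\Omega\subseteq\mathbb F_2^n$ together with a subspace $U$, such that $2^{\dim U}\le N$ and $\Omega$ is empty or a coset of $U^\perp$.

**Lemma 6.2** *Suppose that condition 1 of Definition 3.3 holds for an initial segment of the active constraints. Then the labels of constants, and of the variables defined in this segment, have the following descriptions. These can be computed in polynomial time.*

1. *A form has an affine label.*
2. *A span has label $(\bigvee_{f\in B}f_g,\ \bigvee_{f\in B}f_c)$ for a set $B$ of affine labels.*
3. *For a coset, $\beta$ is an affine function of $g$. There is a guard such that $\nu=0$ exactly when $g\in\Omega$.*
4. *A list, pointer or array has a guard, and is off exactly when $g\notin\Omega$. For $g\in\Omega$, the following hold, where $e$ ranges over $U$.*
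   - *A list label is determined by the values $e\cdot a$ and $e\cdot a'$.*
   - *In a pointer label, $P$ is determined by the values $e\cdot a$, and $P'$ by the values $e\cdot a'$.*
   - *For each choice of the values $e\cdot a$, an array label is $(\bigvee_{f\in B}f_c,\ f'_c,\ f'_w)$, for a set $B$ of affine labels and an affine label $f'$.*
5. *A data or state label is constant, or is obtained by rule 8 from labels as above.*

**Proof.** We use induction along the constraints. Constants have such descriptions, with zero linear parts and $U=0$. Parts 1, 2 and 5 follow directly from the rules.

For part 3, the zero set $\Omega$ of $\nu$ is defined by affine equations in $g$. If it is empty, take $U=0$. Otherwise it is a coset of some $U^\perp$. Let $e$ be the linear part of $\beta$. We claim that each nonzero vector of $e+U$ is the linear part of the first coordinate of some coset variable defined so far.

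The claim is clear for constants and for the first coset rule. In the second rule, the premises have the same $\Omega$ and the same subspace $U'$. Let their linear parts be $e$ and $e'$. The new subspace is $U=U'+\langle e+e'\rangle$, so
$$e+U=(e+U')\cup(e'+U').$$
This proves the claim, which gives $2^{\dim U}\le N$.

For part 4, rule 4 inherits the guard of its premise. Rules 5 to 7 preserve the guard of their first premise. Suppose that $\Omega\ne\emptyset$. In rules 5 and 6, the requirement that $f_g$ vanish on $\Omega$ places the linear part of $f$ in $U$. In rule 7, the array and the pointer have the same $\Omega$, and hence the same $U$. The descriptions are therefore preserved. They are stored as tables with at most $|\Sigma|^{2\dim U}\le N^{2\kappa}$ rows. □

**Lemma 6.3** *Coherence can be decided in polynomial time.*

**Proof.** Suppose we are given a bounded number of labels as in Lemma 6.2, possibly with translated arguments, and a condition on their values. We show how to decide whether some $\tau$ satisfies the condition.

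A bounded number of guards is involved. Split into cases according to the values $e\cdot a$ and $e\cdot a'$, with $e$ ranging over bases of their subspaces. There are $N^{O(1)}$ cases, each defining an affine subspace of $G^n$ over $\mathbb F_2$. Within a case, each label is determined by the membership of $\tau$ in a bounded number of explicit affine subspaces. Indeed, a disjunction of affine functions vanishes on an affine subspace or nowhere. We can count the points with any given membership pattern by inclusion–exclusion and Gaussian elimination. This decides the question.

Now test condition 1 of Definition 3.3 for each active constraint in turn, stopping at the first failure. Each test is a question of the above kind, and so is each test for condition 2. A universal variable that is a conclusion, a premise of a non-input rule, or the argument of $R_0$ causes an immediate failure. For condition 3, compare $h_z(\tau)$ with $h_z(\tau+\tau')$, for each $\tau'$ supported on one universal variable that follows $z$. □

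### 6.2 Flags

From now on, assume that $\Phi$ is coherent. An active term of a state sort is *live* if, for some $\tau$, its label is not off and has $\chi=0$. Only live variables can have their flags raised.

**Lemma 6.4** *For each live term $z$ there are a subspace $X\subseteq\mathbb F_2^n$ and vectors $g^*,c^*$ with the following properties.*

1. *The label of $z$ is not off exactly when $g\in g^*+X^\perp$. In that case $\chi=X[c+c^*]$.*
2. *Let $g=g^*$, $c=c^*+\eta$ and $w=\xi$. If $X\ne0$, then each of $t_1,\ldots,t_r$ is the trace at $(\eta,\xi)$ of an entry over $X$. The same holds for $t_0$ once $a$ is fixed. Moreover, $P$ depends only on $a$, and $P'$ only on $a'$.*
3. *The state premises of any active constraint with conclusion $z$ are live, with the same $X,g^*,c^*$.*
4. *If $z$ is a variable, then $b_z(\tau)=0$ unless $g\in g^*+X^\perp$ and $c\in c^*+X^\perp$. On these cosets, $b_z$ depends only on the values $e\cdot w$ with $e\in X$.*

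*Consequently, each $b_z$ depends only on universal variables that precede $z$.*

**Proof.** For a constant label, take $X=0$. Otherwise the label comes from rule 8. Let $X$ be spanned by the linear parts in the description of its span argument $s$. Since $z$ is live, the zero sets of $s_g$ and $s_c$ are non-empty. They are therefore cosets of $X^\perp$, which gives part 1.

By the last requirement of rule 8, every affine label $f$ that contributes to the description of some $t_i$ has $f_c=0$ on $c^*+X^\perp$. So its linear part $e$ lies in $X$, and $f_c=e\cdot\eta$ at $c=c^*+\eta$. Together with Lemma 6.2, this gives part 2. It also shows that the third coordinate of $t_1$ is an affine form over $X$ in $w$, even when $X=0$.

Part 3 holds because command rules preserve both $\chi$ and being off. For part 4, the relevant functions $\gamma$ vanish outside the two cosets. Inside them, they depend only on flags of state premises and on affine forms over $X$. Part 3 and induction on the stages of the flag computation complete the proof of part 4.

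Thus $b_z$ depends on $y_i$ only if some vector of $X$ has a nonzero $i$th coordinate. By part 1, $h_z$ depends on every such $y_i$. By coherence, these variables precede $z$. □

By Lemma 3.4, the formula $\Phi$ is now false if and only if it has a violation. A violation involving a constant can be detected at $\tau=0$. This is clear for a constant in an $R_0$ constraint. A constant conclusion with $\gamma=1$ is live with $X=0$, and then $\gamma$ does not depend on $\tau$.

It remains to consider each live variable $z_0$ that occurs in an $R_0$ constraint. Fix one, with its $X,g^*,c^*$, and put
$$\psi(w)=b_{z_0}(g^*,0,0,c^*,w).$$
The function $\psi$ is computable in polynomial time and is constant on cosets of $X^\perp$. There is a violation at $z_0$ if and only if $\psi$ takes the value 1. If $2^{\dim X}\le N$, we decide this by trying one point from each coset. So assume that $2^{\dim X}>N$. In particular $X\ne0$, and every live term with this $X$ is a variable.

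### 6.3 From Formulas to Strategies

For a list $\mathbf f$ of $k$ affine labels, let $\mathbf f_a,\mathbf f_{a'}\in\Sigma^k$ be the words formed by their $a$ and $a'$ components. If the linear parts are independent, then both words range over all of $\Sigma^k$, the first as $a$ varies and the second as $a'$ varies. In this subsection we always take $g=g^*$, $c=c^*+\eta$ and $w=\xi$.

**Definition 6.5** *Let $z$ be a live variable with the same $X,g^*,c^*$ as $z_0$. It* represents *the position $(q,F,L,p,R,T)$ if it has sort $q$, the list $F$ is independent, and there are lists $\mathbf f,\mathbf l$ of affine labels with linear parts $F,L$ such that the label of $z$ satisfies the following identically:*

- *$\lambda$ and $\mu$ are the states reached on $(\mathbf f_a,\mathbf f_{a'})$ and $(\mathbf l_a,\mathbf l_{a'})$;*
- *$P=[\mathbf f_a=p]$ and $P'=[\mathbf f_{a'}=p]$;*
- *$t_1,\ldots,t_r$ are the traces of $R$;*
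- *for each word $u$, the triple $t_0$ is the trace of $T[u]$ when $a$ is the lexicographically first vector with $\mathbf f_a=u$.*

By Lemma 6.4(2) and the definition of $H_0$, the variable $z_0$ represents an initial position.

**Lemma 6.6** *Suppose that $z$ represents a position and is the conclusion of an active constraint. Then the prover can execute the command of this constraint. Unless it is a* **renew** *with $L$ dependent, this can be done so that the state premises represent the resulting positions.*

**Proof.** By Lemma 6.4, the triples $t_i$ of each state premise are traces of entries over $X$. We use these entries for whatever registers or array the prover has to choose. Components required to agree with those of $z$ keep their meaning. It remains to check the others.

For **tape**$(\rho)$, choose $a$ with $\mathbf f_a=p$. Then $P=1$, so $\rho(p)$ is defined and $P'^+=[\mathbf f_{a'}=\rho(p)]$ for all $a'$. Since $P'^+$ does not depend on $a$, this holds identically. Choosing $a'$ with $\mathbf f_{a'}=p$ gives $P^+=[\mathbf f_a=\rho(p)]$ in the same way.

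For **update**$(\theta)$, choose $a'$ with $\mathbf f_{a'}=p$, and the first $a$ with $\mathbf f_a=\iota(p)$. Then $t_0$ is the trace of $T[\iota(p)]$, and the rule requires $\theta$ for all $\eta,\xi$. So the move is legal.

For **append**, the requirement on $f_c$ shows that the form premise $f$ has the same linear part as the form in register 1. We append $f$ to $\mathbf l$, and $\mu^+$ is then correct.

For **renew** with $L$ independent, replace $\mathbf f$ by $\mathbf l$, and $\mathbf l$ by the empty list. The requirements give the correct automaton states and the pointer for $0\cdots0$.

For the remaining commands there is nothing further to check. □

**Lemma 6.7** *If $\psi(w)=1$, then the prover has a strategy that wins the game at $w$ within $N$ moves, and in which every position is represented by a variable.*

**Proof.** Consider the computation of flags at $(g^*,0,0,c^*,w)$. The prover maintains a variable with flag 1 that represents the current position, starting with $z_0$. The next move is given by Lemma 6.6, applied to a constraint that first raised this flag.

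For **and**, both state premises had their flags raised at earlier stages. For **or**, at least one did, and the prover selects it. For **stop**, the payoff is 1. A **renew** with dependent $L$ wins at once. In all other cases the single state premise had its flag raised earlier. The stages strictly decrease, so the prover wins within $N$ moves. □

**Proof.** (Proposition 6.1) Test coherence, the violations involving constants, and the variables $z_0$ with $2^{\dim X}\le N$. If any test shows that $\Phi$ is false, output a fixed yes-instance of $\mathsf{SEL}(V)$. Otherwise, we produce a list of pairs for each remaining $z_0$, and output the concatenation of these lists.

Fix $z_0$. Consider each live variable $z$ of sort *scan* with the same $X,g^*,c^*$. Starting at $z$, pass repeatedly to the state premise of the defining constraint, until a variable of sort *end* is reached. Discard $z$ if a command other than **tape** or **update** occurs first. The walk ends within $N$ steps, since premises are defined before conclusions. At the variables of sorts *in* and *sol*, note the affine form given by the third coordinate of $t_1$.

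Keep $z$ only if the forms noted at *in* are constants spelling a string $x$, and those noted at *sol* are $f_1,\ldots,f_{m(x)}$, with linear parts spanning $X$. For each $z$ that is kept, output $(x,C)$, where $C$ does the following on input $v$. It solves the linear system
$$f_j(w)=v_j\qquad(1\le j\le m(x)).$$
It returns 0 if there is no solution, and $\psi(w)$ otherwise. The solutions form a coset of $X^\perp$, so this value is well defined. The circuit can be constructed in polynomial time.

If some $C$ accepts some input, then $\psi$ takes the value 1, and $\Phi$ is false.

Conversely, suppose that $\psi(w)=1$. By Lemma 6.7 and Theorem 4.4(2), some variable $z$ represents a forced position whose record $(x;f_1,\ldots,f_m)$ is as described in that theorem. By Lemma 6.6, the walk from $z$ follows legal moves. It therefore follows the forced play, and notes exactly this record. So $z$ is kept. The string $v=(f_1(w),\ldots,f_m(w))$ lies in $V(x)$, and $C(v)=\psi(w)=1$. □

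**Proof.** (Theorem 2.4) Define a search problem $V'$ by
$$V'(\langle x,C\rangle)=\{v\in V(x):C(v)=1\},$$
with no solutions for malformed inputs. Let $\Gamma=\Gamma_{V'}$. It is computable from $V$, and has a semilattice polymorphism by Proposition 3.2.

Given an instance of $\mathsf{SEL}(V)$, apply Proposition 5.1 to each pair $\langle x,C\rangle$ and take the conjunction of the resulting formulas on disjoint variables. This reduces the complement of $\mathsf{SEL}(V)$ to $\mathsf{QCSP}(\Gamma)$, which is a special case of $\mathsf{QCSP_c}(\Gamma)$.

By Proposition 6.1, the latter problem reduces to the complement of $\mathsf{SEL}(V')$. Finally, $\mathsf{SEL}(V')$ reduces to $\mathsf{SEL}(V)$: discard malformed inputs and replace each pair $(\langle x,C\rangle,C')$ by $(x,C\wedge C')$. □

## 7 Consequences

This section applies Theorem 2.4 to particular search problems. Every language obtained has a semilattice polymorphism, and every statement holds equally for $\mathsf{QCSP_c}$.

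**Theorem 7.1** *Let $V$ be a search problem with $|V(x)|$ polynomially bounded. There is a language $\Gamma$ such that $\mathsf{QCSP}(\Gamma)$ is polynomial-time Turing equivalent to computing $V(x)$ from $x$. If every $x$ has exactly one solution, then $\mathsf{QCSP}(\Gamma)$ is in NP $\cap$ coNP.*

**Proof.** Given the sets $V(x)$, we decide $\mathsf{SEL}(V)$ by evaluating the circuits. Conversely, an oracle for $\mathsf{SEL}(V)$ tells us whether a string is a prefix of a solution, so we can list $V(x)$ by a search over prefixes. If solutions exist and are unique, guessing them certifies either answer to $\mathsf{SEL}(V)$. □

**Corollary 7.2** *There is a language $\Gamma$ such that $\mathsf{QCSP}(\Gamma)$ is in NP $\cap$ coNP and is polynomial-time Turing equivalent to integer factoring.*

**Proof.** Let the solution for an integer be a fixed-length encoding of its sorted list of prime factors, and give all other strings one dummy solution. Solutions can be checked in polynomial time by [1]. □

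Theorem 7.1 applies in the same way to inverting any injective, length-preserving, polynomial-time function. It also applies to computing the values of discounted payoff games, which form the unique solution of a system of optimality equations [22].

Zhuk asked whether, when $\mathsf{QCSP}(\Gamma)$ is in NP, one can always compute in polynomial time a set of plays that suffices for the universal player [20, Question 3]. For the language of Corollary 7.2, such a set would turn each instance into a polynomial-size instance of a tractable CSP. So the answer is negative unless factoring can be done in polynomial time.

For the remaining results, define a *switch* to be a deterministic machine that runs forever, is *open* or *closed* at each step, and can read a log of its earlier steps. Let $D$ consist of 0 and the steps at which it is open. Define a search problem by $V_D(1^n)=\{0,1\}^n$ for $n\in D$, with no other solutions. Clocked machines for $V_D$ can be computed from the switch.

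The problem $\mathsf{SEL}(V_D)$ is circuit satisfiability for circuits whose number of inputs lies in $D$. It is in P if $D$ is finite. It is NP-complete if $D$ is cofinite, as one can add dummy inputs.

Let $M_0,M_1,\ldots$ enumerate the polynomially clocked oracle machines. Following Ladner [16], we give a switch two kinds of task.

- *Task $A_i$.* Stay open, and search for an input on which $M_i$, with empty oracle, disagrees with $\mathsf{SEL}(V_D)$.
- *Task $B_i$.* Stay closed, and search for an input on which $M_i$, with oracle $\mathsf{SEL}(V_D)$, disagrees with SAT.

Each search examines the inputs in order, by brute force. Each input involves only a finite part of $D$, and the switch waits until that part has been logged.

**Lemma 7.3** *If P $\ne$ NP, then every task that is started is completed.*

**Proof.** If $A_i$ runs forever, then $D$ is cofinite and $M_i$ decides an NP-complete problem. If $B_i$ runs forever, then $D$ is finite and $M_i$ decides SAT with an oracle in P. □

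**Theorem 7.4** *If P $\ne$ NP, then there is a language $\Gamma$ such that $\mathsf{QCSP}(\Gamma)$ is in coNP, is not in P, and is neither NP-hard nor coNP-hard, even under Turing reductions.*

**Proof.** Let the switch perform $A_0,B_0,A_1,B_1,\ldots$ in turn. By Lemma 7.3, the problem $\mathsf{SEL}(V_D)$ is not in P, and SAT does not Turing reduce to it. It is in NP. Apply Theorem 2.4. □

**Theorem 7.5** *From a Turing machine $M$ one can compute a language $\Gamma$ such that $\mathsf{QCSP}(\Gamma)$ is in P if $M$ halts on the empty input, and is coNP-complete otherwise. Moreover, if P $\ne$ NP, then the set of languages $\Gamma$ with $\mathsf{QCSP}(\Gamma)$ in P is $\Sigma^0_2$-complete.*

**Proof.** For the first statement, use a switch that simulates $M$ and stays open until $M$ halts.

The set in the second statement is $\Sigma^0_2$, since membership says that some clocked machine is correct on all instances. For hardness, we reduce from the $\Sigma^0_2$-complete problem of deciding whether a recursively enumerable set is finite [17]. The switch enumerates the given set while closed. Whenever a new element appears, it performs the next task $A_i$.

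If the set is finite, then $D$ is finite by Lemma 7.3, and $\mathsf{SEL}(V_D)$ is in P. If the set is infinite, then all tasks $A_i$ are completed, and $\mathsf{SEL}(V_D)$ is not in P. Theorem 2.4 computes the required language. □

In particular, unless P = NP, neither the tractable nor the intractable languages can be effectively enumerated. Tractability therefore cannot be characterized by the existence of a polymorphism, of any arity, with some decidable property. Nor can intractability be characterized by the existence of a gadget that can be effectively checked.

These phenomena arise in the case that Chen left open. An algebra with a semilattice operation has no G-set as factor. By [7, Theorem 6.4 and Proposition 5.2], each of our languages whose QCSP is not in P therefore has a sink as a factor of its algebra of idempotent polymorphisms.

The domains in our construction are very large, and our results do not rule out classifications for small domains or for special families such as graphs. We do not know the smallest domain on which an intermediate problem occurs. We also leave open whether problems not known to have few solutions, such as graph isomorphism, are equivalent to QCSPs.
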